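\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\hu}{{\mathcal H}^1}
\newcommand{\T}{{\mathcal T}}
\newcommand{\db}{\bar\partial}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\title[A second order characterization of regularity]
{A second order characterization of regularity for the planar Mumford-Shah functional}
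\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A critical point of the homogeneous Mumford-Shah functional in the plane is shown to have locally finite Morse index if and only if its discontinuity set is, up to a negligible set, a locally finite network of smooth arcs, which end at crack tips or meet at balanced junctions. No minimality is assumed, the discontinuity set is a priori only rectifiable, and the function may be vector valued. The Mumford-Shah conjecture for vector valued $L^1$-local minimizers is obtained as a consequence.
\end{abstract}
\maketitle

\section{Introduction}

This paper shows that the regularity of the Mumford-Shah problem in the plane is a consequence of the first and second order conditions alone.

On an open set $\Om\subset\R^2$ we consider the homogeneous functional
\begin{equation}\label{MS}
F(u,K)=\int_\Om|\nabla u|^2+\hu(K),
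\end{equation}
where $K$ is a rectifiable set and $u:\Om\to\R^d$ is a special function of bounded variation which jumps only on $K$. Mumford and Shah \cite{MS} conjectured that, for a minimizer with $d=1$, the set $K$ is a locally finite union of $C^1$ arcs, which either have free ends or meet in threes at equal angles. The conjecture was reduced to a classification of global minimizers by a long series of works. These include the density estimates of \cite{DCL}, the $\e$-regularity theorems of \cite{Dav} and \cite{AFP}, the blow-up analysis of \cite{Bon,BD,DL}, and the study of free ends in \cite{AM,DFG}; see \cite{DF} for a complete account. The classification was recently completed, and the conjecture proved, by Deangelis \cite{Dea} (see also \cite{OAI}). His argument excludes bounded components of a global minimizer by adding the second variations along two orthogonal translations.

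The second variation of \eqref{MS} was introduced by Cagnetti, Mora, and Morini \cite{CMM}. They proved that its nonnegativity is necessary for minimality, and that its positivity is sufficient for minimality under small smooth deformations of the regular part of $K$. Further sufficiency results were obtained in \cite{BM,Cri}. In these papers regularity is an assumption. On the other hand, the regularity theory recalled above relies from its first step on comparison with competitors which erase a part of $K$ or insert new curves. Such comparisons are not available for critical points, like those which arise as limits of phase field approximations (see \cite{BMR}). It is therefore natural to ask what the second order condition implies by itself.

We give a complete answer in two dimensions. We prove (Theorem~\ref{thm:main}) that
\begin{quote}
{\em a critical point $(u,K)$ has locally finite Morse index if and only if $K$ is, up to an $\hu$-negligible set, a locally finite network of smooth arcs, which either have free ends or meet with distinct unit tangents adding up to zero.}
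\end{quote}
The set $K$ is not supposed to be closed, and no density bound is required. Only smooth deformations of the domain and additive perturbations of $u$ enter the definition of the index. For minimizers, and even for local minimizers in the $L^1$ topology, the junctions are triple. This gives the Mumford-Shah conjecture for \eqref{MS} with any $d\geq1$ (Corollary~\ref{cor:min}). The only theorem on Mumford-Shah regularity that we use without proof is that of \cite{DFG}, which prevents a single arc from spiralling around its end.

There are two main difficulties. The first is to show that $K$ is closed and locally connected (Theorem~\ref{thm:conn}). We start from the two translations of \cite{Dea}. In a bounded domain they leave a positive error, and without density bounds this cannot be removed by passing to a blow-up limit. Instead we pair the translations, through the bilinear form of the second variation, with the conformal field $z^2$. The pairing produces the length of the translated piece, and we find that the mean jump of $u$ on every small detached piece is bounded away from zero. A second pairing shows that this is impossible.

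The second difficulty has no counterpart for minimizers. Blow-ups of a connected critical set may have multiplicity $m\geq2$. In this case $K$ consists of $m$ almost parallel sheets, which may touch each other infinitely often. We show (Proposition~\ref{prop:sheets}) that at a suitable scale the sheets behave like $m$ particles on a line, pressed together by constant forces, and that this system is unstable under a simultaneous dilation of space and time.

We do not know whether critical points of locally infinite index exist. Fidelity terms and higher dimensions are not considered here.

The paper is organized as follows. Section~\ref{sec:prel} contains the notation. In Section~\ref{sec:var} we compute the second variation and state the main result. Connectedness is proved in Section~\ref{sec:conn}, and its first order consequences are drawn in Section~\ref{sec:first}. Multiple sheets are excluded in Section~\ref{sec:inst}. The two implications of the main theorem are proved in Sections~\ref{sec:reg} and~\ref{sec:stab}. The Appendix contains the proofs of two lemmas.

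\section{Notation and preliminaries}\label{sec:prel}

\noindent{\bf Complex notation.}
We identify $\R^2$ with $\C$, write $z=x+iy$, and set $\partial=\frac12(\partial_x-i\partial_y)$, $\db=\frac12(\partial_x+i\partial_y)$. For $a,b\in\C^d$ we put $a\cdot b=\sum_\alpha a_\alpha b_\alpha$ and $|a|^2=a\cdot\bar a$. The euclidean product of gradients is $\langle\nabla u,\nabla w\rangle$. Discs are denoted by $B_r(z)$, or by $B_r$ if $z=0$. Integrals without an explicit measure are Lebesgue integrals.
\medskip

\noindent{\bf Admissible pairs.}
We refer to \cite{AFP} for $SBV$ functions. A pair $(u,K)$ is {\em admissible} if $K\subset\Om$ is a countably $\hu$-rectifiable Borel set, the restriction $\mu$ of $\hu$ to $K$ is locally finite, $u\in SBV_{loc}(\Om;\R^d)$, $\nabla u\in L^2_{loc}$, and $\hu(S_u\setminus K)=0$. We denote by $\tau$ a unit tangent to $K$, by $\nu=i\tau$ the normal, and by $[u]=u^+-u^-$ the jump. We set
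$$
f:=u_x-iu_y\in\C^d,\qquad q:=f\cdot f.
$$
For $U\subset\Om$ open, $\T(U)$ is the space of real functions $w\in SBV(U)$ with compact support, such that $\nabla w\in L^2$ and $\hu(S_w\setminus K)=0$. Since $Dw=(w_x+iw_y)+[w]\nu\mu$ is curl free,
\begin{equation}\label{curl}
\int(\varphi_xw_y-\varphi_yw_x)=-\int[w]\,\partial_\tau\varphi\,d\mu
\end{equation}
for every smooth $\varphi$. The same holds with $u$ in place of $w$ if $\varphi$ has compact support. The rescaled pairs
\begin{equation}\label{scale}
u_r(z):=r^{-1/2}u(rz),\qquad K_r:=K/r
\end{equation}
satisfy $F(u_r,K_r)=F(u,K)/r$.
\medskip

\noindent{\bf Lipschitz functions.}
A Lipschitz function $X$ with compact support has a tangential derivative $\partial_\tau X$ at $\mu$-a.e.\ point. The tangential derivatives of its mollifications converge to it weakly in $L^2(\mu)$, because they do so on every $C^1$ curve. By Mazur's lemma there are smooth $X_n$ such that $\nabla X_n\to\nabla X$ boundedly a.e.\ and $\partial_\tau X_n\to\partial_\tau X$ in $L^2(\mu)$. We use this without further mention to insert Lipschitz functions in identities and inequalities stated for smooth ones.
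\medskip

\noindent{\bf Continua.}
A continuum is a compact connected set. A continuum of finite length is arcwise connected and is a Lipschitz image of $[0,1]$. If continua $\Gamma_n$ converge to $\Gamma$ in the Hausdorff metric, then $\hu(\Gamma\cap A)\leq\liminf_n\hu(\Gamma_n\cap A)$ for every open set $A$ (Go\l ab's theorem; see, e.g., \cite[Section~3]{DT}). The following lemma is proved in the Appendix.

\begin{lemma}\label{lm:arc}
Let $\Gamma\subset\overline B_\ell(p)$ be a continuum with $\hu(\Gamma\setminus K)=0$, and let $\overline B_{3\ell}(p)\subset\Om$. Let $\sigma_1,\sigma_2$ be probability measures on $\Gamma$ with finite logarithmic energy, and let $L$ be the logarithmic potential with $\Delta L=\sigma_1-\sigma_2$. Then there is $w\in\T(\Om)$, supported in $\overline B_{3\ell}(p)$, such that $\|\nabla w\|_2\leq C\|\nabla L\|_2$, with $C$ universal, and
$$
\int[w]\,\partial_\tau\varphi\,d\mu=\int\varphi\,d(\sigma_2-\sigma_1)\qquad\text{for every smooth }\varphi.
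$$
\end{lemma}

\section{The second variation}\label{sec:var}

A {\em variation in $U$} is a pair $\xi=(X,w)$ with $X\in C^\infty_c(U;\C)$ and $w\in\T(U)^d$. We write $f_w:=w_x-iw_y$. Energies are computed on a relatively compact open set containing the support of~$\xi$.

\begin{proposition}
Let $\Psi_t=I+tX$. Then
$$
F\big((u+tw)\circ\Psi_t^{-1},\Psi_t(K)\big)=F(u,K)+t\,\delta F(\xi)+t^2Q(\xi)+O(t^3),
$$
where
\begin{align}
\delta F(\xi)&=2\int\langle\nabla u,\nabla w\rangle+\re\Big(\int\bar\tau\,\partial_\tau X\,d\mu-2\int q\,\db X\Big),\nonumber\\
Q(\xi)&=\int\Big(|f_w|^2+2|f|^2|\db X|^2-4\re(f\cdot f_w\,\db X)+2\re(q\,\partial X\,\db X)\Big)
+\frac12\int\big(\im(\bar\tau\,\partial_\tau X)\big)^2d\mu.\label{Q}
\end{align}
\end{proposition}

\begin{proof}
Let $\beta=\db\Psi_t/\partial\Psi_t=t\,\db X-t^2\partial X\,\db X+O(t^3)$ and $g=f+tf_w$. By a change of variables the energy equals
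$$
\int\frac{(1+|\beta|^2)|g|^2-2\re(\beta\,g\cdot g)}{1-|\beta|^2}+\int|1+t\bar\tau\,\partial_\tau X|\,d\mu,
$$
and it suffices to expand in $t$.
\end{proof}

\begin{definition}
An admissible pair is a {\em critical point} if $\delta F(\xi)=0$ for all variations in $\Om$, that is,
\begin{align}
\int\langle\nabla u,\nabla w\rangle&=0&&\text{for every }w\in\T(\Om)^d,\label{outer}\\
2\int q\,\db X&=\int\bar\tau\,\partial_\tau X\,d\mu&&\text{for every }X\in C_c^\infty(\Om;\C).\label{inner}
\end{align}
Its {\em Morse index in $U$} is the supremum of the dimensions of the spaces of variations in $U$ on which $Q$ is negative definite. It is {\em stable in $U$} if this index is zero.
\end{definition}

When $X$ moves only a smooth part of $K$, the infimum of $2Q(X,w)$ over $w$ is the quadratic form of \cite{CMM}.

\begin{definition}
A relatively closed set $K\subset\Om$ is a {\em regular network} if near each $z_0\in K$ it consists of $n\geq1$ arcs issuing from $z_0$, otherwise disjoint and of class $C^{1,1}$ up to $z_0$, and if for $n\geq2$ their unit tangents at $z_0$ are distinct and have zero sum. We call $z_0$ a {\em tip} if $n=1$ and a {\em junction} if $n\geq3$.
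\end{definition}

Tips and junctions form a locally finite set. We can now state the main result.

\begin{theorem}\label{thm:main}
For a critical point $(u,K)$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] every point of $\Om$ has a neighbourhood in which $(u,K)$ has finite Morse index;
\item[(ii)] $K$ coincides with a regular network up to an $\hu$-negligible set.
\end{itemize}
In this case the network is of class $C^\infty$ away from tips and junctions, $\nabla u$ is locally bounded away from the tips, and $|\nabla u(z)|^2\leq C/|z-z_0|$ near each tip $z_0$.
\end{theorem}

Junctions of every order occur: by \eqref{Q}, any balanced union of half-lines from the origin, with $u$ constant in each sector, is a stable critical point.

We say that $u$ is an {\em $L^1$-local minimizer} if $(u,S_u)$ is admissible and each point lies in a disc $B\subset\subset\Om$ where the energy of $(u,S_u)$ does not exceed that of $(\tilde u,S_{\tilde u})$, whenever $\{\tilde u\neq u\}\subset\subset B$ and $\|\tilde u-u\|_{L^1}$ is small enough.

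\begin{corollary}\label{cor:min}
Let $d\geq1$ and let $u$ be an $L^1$-local minimizer. Then $S_u$ coincides, up to an $\hu$-negligible set, with a regular network whose junctions consist of three arcs meeting at angles of $2\pi/3$.
\end{corollary}

In the rest of the paper $(u,K)$ is a critical point.

\begin{remark}\label{rm:trunc}
Both $\delta F$ and $Q$ depend only on $\nabla u$ and $\mu$. For a.e.\ $r$ the two traces of $u$ on $\partial B_r$ agree with the restriction of $u$, which is an $SBV$ function of one variable jumping only on $K$. Let $\tilde u$ be obtained by truncating each component of $u$, inside $B_r$, at its infimum and supremum on $\partial B_r$. By \eqref{outer} with $w=u-\tilde u$ we get $\nabla\tilde u=\nabla u$. Hence we may always replace $u$ by $\tilde u$.
\end{remark}

The first implication of the next lemma is a classical observation on minimal surfaces (cf.\ \cite{FC}).

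\begin{lemma}\label{lm:index}
If the index is finite near $0$, then $(u,K)$ is stable in $B_r\setminus\{0\}$ for some $r>0$. Conversely, if it is stable in $B_r\setminus\{0\}$, then $Q(X,w)\geq0$ for every $w\in\T(B_r)^d$ and every Lipschitz $X$ with compact support in $B_r$ and $X(0)=0$. In particular, the index in $B_r$ is then at most $2$.
\end{lemma}

\begin{proof}
If the first statement fails, there are infinitely many variations with disjoint supports on which $Q$ is negative. For the second one, we make $X$ vanish near $0$ by a standard cut-off, which keeps $\nabla X$ bounded. We make $w$ vanish near $0$ by a truncation followed by a logarithmic cut-off. The form $Q$ is continuous along these approximations.
\end{proof}

The following identity is a complex form of the computation in \cite[Section~3]{Dea}.

\begin{lemma}\label{lm:two}
Let $\eta$ be a real Lipschitz function with $\partial_\tau\eta=0$ $\mu$-a.e., and let $W\in H^1(\Om;\C^d)$, both with compact support. Then
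$$
\sum_{e\in\{1,i\}}Q\big(e\eta,\re(eW)\big)=4\int|\db W-f\,\db\eta|^2.
$$
\end{lemma}

\begin{proof}
For $w=\re(eW)$ we have $f_w=e\,\partial W+\bar e\,\overline{\db W}$. In \eqref{Q} the surface term vanishes, and the terms containing $e^2$ cancel in the sum. What remains is
$$
\int\Big(2|\partial W|^2+2|\db W|^2+4|f\,\db\eta|^2-8\re\big(\db\eta\,f\cdot\overline{\db W}\big)\Big).
$$
It is now enough to recall that $\int|\partial W|^2=\int|\db W|^2$.
\end{proof}

\section{Connectedness of the discontinuity set}\label{sec:conn}

\begin{theorem}\label{thm:conn}
Let $B_4\subset\subset\Om$, let $0\in\supp\mu$, and let $(u,K)$ be stable in $B_1\setminus\{0\}$. Then $\supp\mu$ coincides near $0$ with a nondegenerate continuum $\Gamma\subset\overline B_1\cap\supp\mu$ such that $\hu(\Gamma\setminus K)=0$.
\end{theorem}

\begin{proof}
By Remark~\ref{rm:trunc} we can assume that $u$ is bounded in $B_1$. In this proof constants may depend on $(u,K)$.

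\step{Step 1. The components of $K$.}
As in transport problems with free regions (see \cite{BOS}), we set $K'=K\cap B_1$ and consider the pseudo-distance
$$
d_K(z,z'):=\inf\{\hu(\Gamma\setminus K'):\ \Gamma\text{ is a continuum containing }z,z'\}.
$$
We have $|z-z'|-\hu(K')\leq d_K(z,z')\leq|z-z'|$, so the classes $\Gamma(z):=\{d_K(z,\cdot)=0\}$ are compact. Any two points of a class are joined in it by an arc which is contained in $K'$ up to a negligible set. To see this, apply Go\l ab's theorem to a minimizing sequence, in the complement of a compact subset of $K'$ of almost full measure.

Consequently, only finitely many classes have diameter larger than a given positive number. Moreover, $\mu$ has positive lower density at every point of a nondegenerate class. Such a class is therefore a continuum in $\overline B_1\cap\supp\mu$, and by the density theorem it is contained in $K$ up to a negligible set.

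If $\eta$ is Lipschitz with respect to $d_K$, then $\partial_\tau\eta=0$ at $\mu$-a.e.\ point of $B_1$. Indeed, if $z$ is a density point of $K'$ on a $C^1$ curve, then $d_K(z,z')=o(|z-z'|)$ along that curve.

Let $\mathcal N_\rho$ be the set of Lipschitz functions $\eta\geq0$ with compact support in $B_\rho\setminus\{0\}$ and with $\partial_\tau\eta=0$ $\mu$-a.e. We define
$$
M(\eta):=\int\eta\,d\mu,\qquad b(\eta):=\frac1{2\pi}\int\eta\,[u]\,\nu\,d\mu\in\C^d.
$$
We have to show that $\supp\mu\subset\Gamma(0)$ near $0$; since $\mu$ has no atoms, $\Gamma(0)$ is then nondegenerate. Assume by contradiction that there are points $z_n\in\supp\mu\setminus\Gamma(0)$ tending to $0$. The diameters of $\Gamma(z_n)$ tend to zero. Normalizing $(t_n-d_K(z_n,\cdot))_+$ with $t_n$ small, we obtain
\begin{equation}\label{etan}
\eta_n\in\mathcal N_{\rho_n},\qquad\rho_n\to0,\qquad M(\eta_n)=1.
\end{equation}

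\step{Step 2. Pairing with a conformal field.}
We claim that there is $\rho_0>0$ such that
\begin{equation}\label{key}
M(\eta)\leq C|b(\eta)|\qquad\text{for every }\eta\in\mathcal N_{\rho_0}.
\end{equation}
Let $\eta\in\mathcal N_\rho$ with $\rho\leq1/8$, and let $W:=\frac1{\pi z}*(f\,\db\eta)$. Then $W\in H^1_{loc}(\C;\C^d)$ and $\db W=f\,\db\eta$. By \eqref{curl} and \eqref{outer} we have $2\int f\,\db\varphi=i\int[u]\,\partial_\tau\varphi\,d\mu$ for every Lipschitz $\varphi$ with compact support in $B_1$. The choice $\varphi(\zeta)=\eta(\zeta)/(z-\zeta)$ gives, for $|z|\geq2\rho$,
\begin{equation}\label{W}
W(z)=\frac1{2\pi}\int\frac{\eta\,[u]\,\nu}{(z-\zeta)^2}\,d\mu(\zeta)=\frac{b(\eta)}{z^2}+O\Big(\frac{\rho M(\eta)}{|z|^3}\Big),
\end{equation}
with the corresponding expansion for $W'$. Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$, and set $\xi_e=(e\eta,\re(e\chi W))$ for $e=1,i$. Lemmas~\ref{lm:index} and~\ref{lm:two} yield
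$$
0\leq Q(\xi_e)\leq4\int|W\db\chi|^2\leq C\big(|b(\eta)|+\rho M(\eta)\big)^2.
$$
Let $\langle\cdot,\cdot\rangle_Q$ be the symmetric bilinear form associated with $Q$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{CS}
|\langle\xi_e,\xi\rangle_Q|\leq C\big(|b(\eta)|+\rho M(\eta)\big)\,Q(\xi)^{1/2}
\end{equation}
for every $\xi$ as in Lemma~\ref{lm:index}. We take $\xi=(Y,0)$, where $Y\in C_c^\infty(B_{1/2};\C)$ is fixed and equals $z^2$ on $B_{1/4}$. Since $\db Y$ and $\eta$ have disjoint supports, \eqref{Q} gives
$$
\langle\xi_e,\xi\rangle_Q=\re\Big\{e\Big(\int q\,\db(2z\eta)-2\int f\cdot W'\,\db Y\Big)\Big\}.
$$
By \eqref{inner} with $X=z\eta$ the first integral equals $M(\eta)$. Estimating the second one by \eqref{W} and using \eqref{CS}, we obtain $M(\eta)\leq C(|b(\eta)|+\rho M(\eta))$. This proves \eqref{key}.

In particular, along a subsequence, $b(\eta_n)\to b_\infty\neq0$.

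\step{Step 3. Pairing with outer variations.}
Let $w\in\T(B_{1/2}\setminus\{0\})^d$, and take $\eta=\eta_n$ with $n$ so large that $w=0$ in $B_{3\rho_n}$. As $W'$ is holomorphic near the support of $w$,
$$
\langle\xi_e,(0,w)\rangle_Q=\re\Big(e\int W'\cdot\overline{f_w}\Big)=-\re\Big(e\int W'\cdot[w]\,\nu\,d\mu\Big).
$$
We let $n\to\infty$ in \eqref{CS} and select a nonzero component of $b_\infty$. This gives
\begin{equation}\label{thin}
\Big|\int[w]\,\nu\,z^{-3}\,d\mu\Big|\leq C\|\nabla w\|_2\qquad\text{for every }w\in\T(B_{1/2}\setminus\{0\}).
\end{equation}
The inequality extends to complex valued $w$.

We deduce that for $p\neq0$ small
\begin{equation}\label{small}
{\rm diam}\,\Gamma(p)\leq C|p|^3.
\end{equation}
Indeed, suppose that $\Gamma(p)$ is not contained in $B_\ell(p)$, where $\ell\leq|p|/100$. Then it contains an arc in $\overline B_\ell(p)$ from $p$ to a point $p'\in\partial B_\ell(p)$. For $0\leq t\leq\ell$ let $p(t)$ be the first point of the arc such that $p(t)-p$ has component $t$ in the direction of $p'-p$. Let $\sigma_1,\sigma_2$ be the images under $t\mapsto p(t)$ of the uniform probability measures on $[0,\ell/2]$ and $[\ell/2,\ell]$. They give mass at most $4s/\ell$ to any disc of radius $s$, so the function $w$ of Lemma~\ref{lm:arc} satisfies $\|\nabla w\|_2\leq C$. Moreover $|\int z\,d(\sigma_2-\sigma_1)|\geq\ell/2$. By Taylor's formula and \eqref{thin},
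$$
\frac\ell{2|p|^3}\leq\Big|\int z^{-2}\,d(\sigma_2-\sigma_1)\Big|=2\Big|\int[w]\,\nu\,z^{-3}\,d\mu\Big|\leq C,
$$
and \eqref{small} follows.

\step{Step 4. Conclusion.}
For $r$ small let $0\leq\varphi\leq1$ be smooth, equal to $1$ on $B_r\setminus B_{r/2}$, supported in $B_{2r}\setminus B_{r/4}$, and such that $|\nabla\varphi|\leq C/r$. From \eqref{thin} with $w=u_\alpha\varphi z^3$ we get $|b(\varphi)|\leq Cr^3$. The functions
$$
\varphi_k(z):=\inf_{z'}\big(\varphi(z')+k\,d_K(z,z')\big)
$$
belong to $\mathcal N_{\rho_0}$ and increase to $\min_{\Gamma(z)}\varphi$. By \eqref{small} this limit differs from $\varphi$ by at most $Cr^2$. Passing to the limit in \eqref{key}, we find $\mu(B_r\setminus B_{r/2})\leq Cr^2$, and hence $\mu(B_r)\leq Cr^2$.

It follows that the radii in $(r/2,r)$ whose circles meet $K$ form a set of measure $O(r^2)$. We can thus choose one of the other circles on which the oscillation of $u$ is at most $C\|\nabla u\|_{L^2(B_r)}$. We truncate $u$ inside it as in Remark~\ref{rm:trunc}. This does not change $W$, and so by \eqref{W} it does not change $b(\eta_n)$. By \eqref{etan} we conclude that $|b_\infty|\leq C\|\nabla u\|_{L^2(B_r)}$. Letting $r\to0$ we get $b_\infty=0$, a contradiction.
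\end{proof}

\section{Critical points with connected discontinuity set}\label{sec:first}

Stability is not used in this section.

\subsection{Decay of the energy}

\begin{definition}
We say that $(u,K)$ is {\em normalized} in a disc $B\subset\subset\Om$ if
\begin{itemize}
\item[(i)] $K\cap B=\supp\mu\cap B$, and every point of this set is joined to $\partial B$ by an arc in $K$;
\item[(ii)] there is a continuous $v\in H^1(B;\R^d)$ with $v_x=-u_y$, $v_y=u_x$, and $v=0$ on $K\cap B$.
\end{itemize}
\end{definition}

The next lemma is a variant of a known property of harmonic conjugates (cf.\ \cite[Section~4]{DT}).

\begin{lemma}\label{lm:norm}
If $B_4\subset\subset\Om$, $K=\supp\mu$, and the conclusion of Theorem~\ref{thm:conn} holds, then $(u,K)$ is normalized in every small disc $B_r$.
\end{lemma}

\begin{proof}
Property (i) is clear. By \eqref{outer} there is $v\in H^1(B_4;\R^d)$ with the required gradient, and it is harmonic off $K$. Let $\sigma_1,\sigma_2$, and $w$ be as in Lemma~\ref{lm:arc}, with the continuum $\Gamma$ of Theorem~\ref{thm:conn}. In \eqref{curl} we let $\varphi$ tend to $v_\alpha$ in $H^1$. For the quasicontinuous representative we get $\int v_\alpha\,d(\sigma_2-\sigma_1)=\int\langle\nabla u_\alpha,\nabla w\rangle=0$. Hence $v$ is quasi everywhere constant on $\Gamma$, say zero. All points of a nondegenerate continuum are regular for the Dirichlet problem, and (ii) follows.
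\end{proof}

Let now $(u,K)$ be normalized in $B$. Then $|v|$ is subharmonic and
\begin{equation}\label{lap}
\Delta|v|^2=2|\nabla v|^2
\end{equation}
in the sense of distributions. The same holds for any continuous $H^1$ function which vanishes on a closed set and is harmonic off it. An example is $v1_U$, where $U$ is a union of components of $B\setminus K$. If a weakly convergent sequence in $H^1$ and its limit both satisfy \eqref{lap}, then the convergence is strong in $H^1_{loc}$.

For $z\in K$ and $B_r(z)\subset B$ we set
$$
E(r)=E(z,r):=\int_{B_r(z)}|\nabla v|^2,
$$
and we denote by $\alpha(r)\leq2\pi$ the largest angle of an arc of $\partial B_r(z)\setminus K$. Let $v_n$ and $v_s$ denote, in the next formula, the normal and tangential derivatives on the circle. By \eqref{lap} and Wirtinger's inequality, for a.e.\ $r$,
\begin{equation}\label{bon}
E(r)=\int_{\partial B_r(z)}v\cdot v_n\,d\hu\leq\|v\|_2\|v_n\|_2\leq\frac{\alpha(r)r}\pi\|v_s\|_2\|v_n\|_2\leq\frac{\alpha(r)}{2\pi}\,rE'(r).
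\end{equation}
This is Bonnet's monotonicity formula \cite{Bon}. It shows that $E(r)/r$ is nondecreasing, so that
$$
\Theta(z):=\lim_{r\to0}E(z,r)/r
$$
exists. It also gives locally $|\nabla v|^2\leq C/{\rm dist}(\cdot,K)$, and hence $v\in C^{0,1/2}_{loc}$.

\begin{proposition}\label{prop:eps}
There are universal constants $\e_0,C>0$ with the following property. If $z\in K$, $B_R(z)\subset B$, and $E(z,R)\leq\e_0R$, then for every union $U$ of components of $B_R(z)\setminus K$
$$
|\nabla v|^2\leq\frac C{R^2}\int_U|\nabla v|^2\qquad\text{in }U\cap B_{R/16}(z).
$$
\end{proposition}

\begin{proof}
We first show that for every centre in $K$ and a.e.\ $r$
\begin{equation}\label{gap}
(\alpha(r)-\pi)_+^3\leq C\big(E(r)/r+E'(r)\big).
\end{equation}
We may assume that the disc is $B_1$ and that $K\cap\partial B_1\subset\{x\leq-s\}$, with $s=\sin\frac{\alpha-\pi}2>0$. The function $g=|z|^2+2x/s+1/2$ is negative on $K\cap\partial B_1$ and at least $1/4$ on $B_{s/8}$. The field $X=g_+\nabla g$ satisfies $\re(\bar\tau\partial_\tau X)\geq2g_+$ and $|X|+|\nabla X|\leq Cs^{-2}$ in $B_1$. We insert it in \eqref{inner}, multiplied by radial cut-offs tending to $1_{B_1}$. This gives $\mu(B_{s/8})\leq Cs^{-2}(E(1)+E'(1))$. Since $\mu(B_{s/8})\geq s/8$, \eqref{gap} follows.

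If $rE'\leq2E$, the right-hand side of \eqref{gap} is at most $CE/r$. Thus by \eqref{bon} we have in any case
$$
rE'(r)\geq\big(2-C(E(r)/r)^{1/3}\big)E(r).
$$
Consider a centre in $K\cap B_{R/2}(z)$ and $r\leq R/2$, so that $E(r)/r\leq2\e_0$. For $\e_0$ small we first obtain $E(r)/r\leq C(r/R)^{1/2}$. Inserting this in the same inequality, we get $E(r)\leq C(r/R)^2E(z,R)$. We apply the mean value inequality on the largest disc avoiding $K$ around a given point, and find $|\nabla v|^2\leq C/R$ in $B_{R/4}(z)$.

Now \eqref{gap} gives $\alpha(r)\leq\pi+C(r/R)^{1/3}$ for centres in $K\cap B_{R/8}(z)$ and $r\leq R/8$. By \eqref{bon} for $v1_U$, the energy of this function also decays like $(r/R)^2$, and we conclude as before.
\end{proof}

\subsection{The stress function}

Equation \eqref{inner} says that the symmetric tensor $\tau\otimes\tau\,\mu+|\nabla u|^2I-2\sum_\alpha\nabla u_\alpha\otimes\nabla u_\alpha$ is divergence free. On any disc it therefore has an Airy stress function $\Phi$, unique up to affine functions, with
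$$
D^2\Phi=\nu\otimes\nu\,\mu+2\sum_\alpha\nabla u_\alpha\otimes\nabla u_\alpha-|\nabla u|^2I.
$$
The function $G:=\Phi_x+i\Phi_y$ belongs to $SBV$ and satisfies
\begin{equation}\label{G}
[G]=\nu\quad\text{on }K,\qquad\overline G\text{ is holomorphic and }\overline G{}'=q\quad\text{off }K.
\end{equation}
If $|\nabla u|^2\leq A$, then $\Phi+\frac A2|z|^2$ is convex.

\begin{remark}\label{rm:trace}
Suppose that $\nabla u$ is bounded, and that $K$ contains the graph of a Lipschitz function $g$ and does not meet the region just above it. By Fatou's theorem $\nabla u$ has a limit from above at a.e.\ point of the graph. This limit is tangential, because $v=0$ on $K$. Denoting its squared norm by $p_+$, we have $q=p_+\bar\tau^2$ on the upper side. By \eqref{G} the trace of $G$ from above satisfies
\begin{equation}\label{trace}
\frac d{dx}G^+(x,g(x))=p_+\,(1+ig'(x)).
\end{equation}
The same holds from below, with $G^-$ and $p_-$. If $K$ is locally a single graph, then $i\tau=G^+-G^-$. Hence the graph is of class $C^{1,1}$, with curvature $p_--p_+$. Schauder estimates for $v$ on the two sides then show that it is of class $C^\infty$, with local bounds.
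\end{remark}

We say that $K$ {\em consists of $m$ sheets} in a region if there it is the union of the graphs of Lipschitz functions $g_1\leq\dots\leq g_m$ which are pairwise distinct a.e.

\begin{lemma}\label{lm:graphs}
Let $(u_n,K_n)$ be critical points in a rectangle $I\times(-b,b)$, with $K_n=\supp\mu_n$, $|\nabla u_n|\leq C$, and $\sup_{K_n}|y|\to0$. Assume that $\Phi_n$ converges locally uniformly to a function which is $C^1$ up to the real axis from both sides. Assume also that the traces $G^\pm$ of its gradient satisfy $G^+-G^-=i\lambda$, where $\lambda>0$ and $\im G^-$ are constant. Then $\lambda$ is an integer $m$. Moreover, over each compact subinterval of $I$ and for $n$ large, $K_n$ consists of $m$ sheets, which tend to zero in $W^{1,\infty}$.
\end{lemma}

\begin{proof}
Let $\e>0$. The functions $\Phi_n$ are uniformly semiconvex, so limits of their gradients belong to the subdifferential of the limit. Hence there is $t\in(0,\e)$ such that, for $n$ large, $G_n(x,y)$ is within $\e$ of the segment $[G^-(x),G^+(x)]$ if $|y|\leq t$, and within $\e$ of $G^\pm(x)$ if $y=\pm t$. By \eqref{G}, $|\re\nu|\leq2\e$ a.e.\ on $K_n$. We orient $\nu$ upwards, so that $\nu=i+O(\e)$.

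On a.e.\ vertical segment $G_n$ has a jump $\nu$ at each point of $K_n$, and its remaining variation is $O(\e)$. The number of jumps is thus $\lambda+O(\e)$. As $\e$ is arbitrary, $\lambda$ is an integer $m$, and for $\e$ small there are exactly $m$ jumps. After the $j$-th one $\im(G_n-G^-)=j+O(\e)$.

The characteristic function of $\{\im(G_n-G^-)>j-\frac12\}$ is therefore a Lipschitz function of $G_n$. This set has finite perimeter, and its reduced boundary lies in $K_n$ and has inner normal $\nu$. Hence it is the epigraph of a $C\e$-Lipschitz function $g_j$. Almost every point of $K_n$ lies on exactly one of these graphs, and the conclusion follows since $K_n=\supp\mu_n$.
\end{proof}

\section{An instability result}\label{sec:inst}

In this section all critical points are normalized in a disc containing the region under consideration. If their sheets tend to the real axis, any weak $H^1$ limit $V$ of multiples of the functions $v_n$ vanishes on the axis and is harmonic off it. We then set
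$$
c_\pm(x):=|V_y(x,0\pm)|^2.
$$
The next lemma identifies the limit problem for almost flat sheets. Its proof is given in the Appendix.

\begin{lemma}\label{lm:flat}
Let $(u_n,K_n)$ be stable critical points in a square $S=(-l,l)^2$, where $K_n$ consists of $m$ sheets $g_j^n$. Assume that for some $\delta_n\to0$
$$
\max_j\|g_j^n\|_{W^{1,\infty}}+\int_S|\nabla u_n|^2\leq C\delta_n.
$$
Along a subsequence let $g^n_j/\delta_n\to\gamma_j$ uniformly and $v_n/\sqrt{\delta_n}\rightharpoonup V$. Set
$$
\bar\gamma:=\frac1m\sum_j\gamma_j,\qquad h_j:=\gamma_j-\bar\gamma,\qquad\Pi:=c_+h_m-c_-h_1\geq0,
$$
and let $\kappa\geq0$ be a weak$^*$ limit of $\frac12\sum_j((g_j^n)'/\delta_n-\bar\gamma')^2$. Then
\begin{equation}\label{energy}
(\kappa+\Pi)'=c_+'h_m-c_-'h_1
\end{equation}
in the sense of distributions. If $c_+$ and $c_-$ are constant, we also have
\begin{equation}\label{dil}
\int(a')^2\,\Pi\leq\frac12\int(a'')^2\sum_jh_j^2\qquad\text{for every }a\in C_c^\infty(-l,l).
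\end{equation}
\end{lemma}

Since $\sum_jh_j=0$, the width $h:=\gamma_m-\gamma_1$ satisfies
\begin{equation}\label{width}
|h_j|\leq h,\qquad\Pi\geq(c_++c_-)h/m.
\end{equation}
Thus the left-hand side of \eqref{dil} is linear in the width, while the right-hand side is quadratic. This is the source of the instability.

\begin{proposition}\label{prop:sheets}
Let $(u_n,K_n)$ be stable critical points in a disc centred at $0$, where $K_n$ consists of $m$ sheets tending to zero in $W^{1,\infty}$. Assume that for a bounded sequence $\delta_n>0$
$$
v_n/\sqrt{\delta_n}\rightharpoonup V\ \text{ in }H^1,\qquad c_+(0)+c_-(0)>0,\qquad\|g^n_m-g^n_1\|_\infty=o(\delta_n).
$$
Then $m=1$.
\end{proposition}

\begin{proof}
Suppose that $m\geq2$ and put $h^n=g_m^n-g_1^n$. After translations tending to zero we have $0\in K_n$ and $h^n(0)>0$. Let $\e\in(0,1)$ be a constant to be chosen in terms of $m$.

\step{Step 1. Choice of the scale.}
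Let $E_n(r)$ be the energy of $v_n$ in $B_r$. Expanding $V$ in sine series on the two half-discs, we see that its energy in $B_r$ has the form
\begin{equation}\label{series}
\sum_{k\geq1}a_kr^{2k},\qquad a_k\geq0,\qquad a_1=\tfrac\pi2(c_+(0)+c_-(0)).
\end{equation}
The convergence is strong in $H^1_{loc}$, so we can fix $R>0$ such that $E_n(R)\leq\e_0R$ and $E_n(R)\leq5E_n(R/2)$ for $n$ large. By Proposition~\ref{prop:eps}, $E_n(r)\leq Cr^2/R$ for $r\leq R$. Let $r_n>0$ be the largest $r\leq R$ such that $\max_{|x|\leq r}h^n\geq\e E_n(r)$. The assumptions imply that $r_n\to0$, and
\begin{equation}\label{select}
\max_{|x|\leq r}h^n\leq\e E_n(r)\quad\text{for }r_n\leq r\leq R,\qquad\text{with equality for }r=r_n.
\end{equation}
In particular, the sheets rescaled by any sequence of radii in $[r_n,R]$ still tend to the real axis.

We claim that for $n$ large $E_n(r)\leq5E_n(r/2)$ for all $r=2^{-j}R\geq r_n$. Otherwise there are $s_n\in[r_n,R]$ with $E_n(s_n)\leq5E_n(s_n/2)$ and $E_n(s_n/2)>5E_n(s_n/4)$. A weak limit of $v_n(s_n\,\cdot)/E_n(s_n)^{1/2}$ is nonzero and has an expansion as in \eqref{series}. The numbers $b_k=4^{-k}a_k$ satisfy
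$$
\sum_kb_k(4^k-5)\leq0\leq\sum_kb_k4^{-k}(4^k-5).
$$
This is impossible, because $(4^k-5)(\frac15-4^{-k})>0$ for every $k$. The claim gives
\begin{equation}\label{doub}
E_n(\Lambda r_n)\leq C\Lambda^{\log_25}E_n(r_n)\qquad\text{for }1\leq\Lambda\leq R/r_n.
\end{equation}

We now rescale by $r_n$ as in \eqref{scale}, keeping the same notation, and we redefine $\delta_n$ as $E_n(r_n)/r_n\to0$. Along a subsequence $v_n/\sqrt{\delta_n}$ converges on the whole plane. By \eqref{series} and \eqref{doub} the limit is linear on each half-plane. Its coefficients $c_\pm$ are constant, and $c_++c_-=2/\pi$.

\step{Step 2. Flatness.}
Here constants depend only on $m$. In the square $(-50,50)^2$ we have $|\nabla u_n|^2\leq C\delta_n$ and $h^n\leq C\delta_n$, by Proposition~\ref{prop:eps}, \eqref{select}, and \eqref{doub}. Subtracting an affine function, we may assume that $\Phi_n=O(\delta_n)$ in $C^1$ below the sheets. Above them $\Phi_n=A_n+O(\delta_n)$ in $C^1$, with $A_n$ affine. By \eqref{G}, $|\nabla\Phi_n|\leq C$ and $\nabla A_n\to im$.

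It follows that $\Phi_n$ and $A_n$ are $O(\delta_n)$ on and between the sheets. Hence $\Phi_n=\max\{A_n,0\}+O(\delta_n)$ in the square. By a rotation tending to the identity we make $A_n$ independent of $x$. On horizontal segments $\Phi_n+C\delta_nx^2$ is convex and has oscillation $O(\delta_n)$, so $|\partial_x\Phi_n|\leq C\delta_n$ in $(-5,5)^2$. By \eqref{G} the slopes of the sheets are at most $C\delta_n$ in this square. The same is true of their heights, since $0\in K_n$.

\step{Step 3. Conclusion.}
We can now apply Lemma~\ref{lm:flat}. The rotation changes widths by a factor $1+o(1)$ and abscissae by $o(1)$. Therefore, by \eqref{select}, the limit width $h$ is $C$-Lipschitz and satisfies
$$
\max_{[-1,1]}h=\e,\qquad\max_{[-4,4]}h\leq16\e.
$$
We use \eqref{dil} with $a'=1$ on $[-k,k]$ and $a$ supported in $(-k-1,k+1)$, for $k=2,3$. By \eqref{width},
$$
\frac{\e^2}C\leq\int_{-2}^2h\leq C\int_{-3}^3h^2\leq C\e\int_{-3}^3h\leq C\e\int_{-4}^4h^2\leq C\e^3.
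$$
This is a contradiction for $\e$ small.
\end{proof}

\section{Regularity of critical points of finite index}\label{sec:reg}

In this section we assume condition (i) of Theorem~\ref{thm:main}, and we prove (ii) together with the last assertion of the theorem. By Lemma~\ref{lm:index} and Theorem~\ref{thm:conn}, applied after translation and scaling, we can replace $K$ by $\supp\mu$. We fix a point of $K$, say $0$. By Lemma~\ref{lm:norm} the pair is normalized in a small disc centred at $0$, and it is stable in the punctured disc. We distinguish two cases according to the value of $\Theta(0)$.

\begin{proposition}\label{prop:junc}
If $\Theta(0)=0$, then $\nabla u$ is bounded near $0$. Moreover, near $0$ the set $K$ consists of $n\geq2$ arcs of class $C^{1,1}$ issuing from $0$, with distinct unit tangents adding up to zero.
\end{proposition}

\begin{proof}
The gradient is bounded by Proposition~\ref{prop:eps}. We divide the rest of the proof into three steps.

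\step{Step 1. The tangent cone.}
The stress function is semiconvex, so $(\Phi(rz)-\Phi(0))/r$ converges to the support function $\Phi_0$ of the convex set $P=\partial\Phi(0)$. Since $\Delta\Phi=\mu$ and $\Phi$ is Lipschitz, $\mu(B_r)\leq Cr$. Hence there are $r_k\to0$ such that $t\mapsto G(r_ke^{it})$ has a bounded number of jumps, while its remaining variation is $O(r_k)$. These functions converge a.e.\ to $\nabla\Phi_0(e^{it})$, which thus takes finitely many values.

So $P$ is a polygon, a segment being regarded as a polygon with two sides. Away from the half-lines spanned by the outer normals to its sides, $G(r\,\cdot)$ converges locally uniformly to a vertex. There it cannot have jumps of size one, and $K_r$ is eventually absent. In particular $P$ is not a point, because $0\in\supp\mu$.

Consider one of these half-lines, and rotate it onto the positive real axis. We apply Lemma~\ref{lm:graphs} to the pairs \eqref{scale}, along arbitrary sequences $r\to0$. It follows that the corresponding side has integer length $m$, and that near the half-line $K$ consists of $m$ sheets $g_j$ on an interval $(0,r_0]$, with
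$$
g_j(0+)=0,\qquad\sigma(x):=\max_j\|g_j'\|_{L^\infty(0,x)}\to0\quad\text{as }x\to0.
$$
It is enough to prove that $m=1$. Indeed, the arcs are then $C^{1,1}$ up to $0$ by Remark~\ref{rm:trace}, and their tangents are the normals to a convex polygon with unit sides.

\step{Step 2. Estimate of the slopes.}
Let $U^+$ and $U^-$ be the curvilinear sectors of the complement of $K$ which lie just above $g_m$ and just below $g_1$. Their angles at $0$ belong to $(0,\pi]$. Let $G^\pm$ and $p_\pm$ be the corresponding traces on these two graphs. We claim that for $x$ small
\begin{equation}\label{slope}
\sigma(x)\leq CJ(x),\qquad J(x):=\int_0^x(p_++p_-).
\end{equation}

Put $h=g_m-g_1$, extended by zero for $x\leq0$, and $T=\{0<x<r_0,\ g_1<y<g_m\}$. We first show that $|v|\leq Ch(x)^2$ in $T\cap\{x<r_0/2\}$. We may assume that $h$ is $\e$-Lipschitz, with $\e=1/20$. For $t>0$ let $k(x)=h(x)+t+\e(x-r_0/2)_+$, and suppose that $|v|/k^2$ attains a positive maximum $A$ over $\overline T$ at $z=x+iy$. In the disc of radius $k(x)/\e$ centred at $z$ we have $k\leq3k(x)$, so $T$ occupies at most a fraction $6\e/\pi$ of it. The function $|v|1_T$ is subharmonic in $\{x<r_0\}$. If the disc were contained in this half-plane, we would get $A\leq54\e A/\pi<A$. Hence $k(x)\geq\e(r_0-x)$, which implies $k(x)\geq\e r_0/4$. Thus $A$ is bounded independently of $t$, as required.

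Interior estimates now give $|\nabla v|\leq C\min\{1,h(x)^2/{\rm dist}(\cdot,K)\}$ in $T$ near $0$, whence
\begin{equation}\label{mid}
\int_{g_1(x)}^{g_m(x)}|\nabla u|^2\,dy\leq Ch(x)^2\leq Cx^2\sigma(x)^2.
\end{equation}
Adding the jumps of $G$ on a vertical segment and using \eqref{trace}, we find for a.e.\ $x$
$$
\sum_j\big(1+g_j'(x)^2\big)^{-1/2}=\im(G^+-G^-)+O(x^2\sigma^2)=m+\int_0^x(p_+g_m'-p_-g_1')+O(x^2\sigma^2).
$$
Therefore $\sigma^2\leq C\sigma J+Cx^2\sigma^2$, which proves \eqref{slope}.

\step{Step 3. Multiplicity one.}
If $v$ vanishes identically in $U^+$ and $U^-$, then by \eqref{slope} all the sheets coincide, so $m=1$. We exclude this case from now on.

Suppose that $v\not\equiv0$ in $U^+$, and let $\beta$ be the angle of this sector. Near $0$ it coincides with a Lipschitz epigraph. Let $\phi$ map this epigraph conformally onto the upper half-plane, fixing $0$ and $\infty$. By Rad\'o's theorem on conformal maps of uniformly convergent Jordan curves (see \cite[Theorem~2.11]{Pom}), $\phi(rz)/|\phi(re^{i\beta/2})|$ tends to $z^{\pi/\beta}$. By reflection, $v\circ\phi^{-1}(\zeta)=\xi\,\im\zeta^k+O(|\zeta|^{k+1})$ for some $k\geq1$ and $\xi\in\R^d\setminus\{0\}$. With $s_+=k\pi/\beta\geq1$ and $N_+(r)=|\phi(re^{i\beta/2})|^k$ we obtain
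$$
\frac{v(rz)}{N_+(r)}\to\xi\,\im z^{s_+},\qquad\frac{N_+(tr)}{N_+(r)}\to t^{s_+},\qquad\int_{U^+\cap B_{2r}}|\nabla v|^2\leq CN_+(r)^2.
$$
If $v\equiv0$ in $U^+$, we set $N_+=0$ and $s_+=\infty$. We define $N_-$ and $s_-$ in the same way, and put
$$
N=\max\{N_+,N_-\},\qquad s=\min\{s_+,s_-\},\qquad\delta_r=N(r)^2/r.
$$
Then $\delta_{tr}/\delta_r\to t^{2s-1}$ for every $t>0$, and $\delta_r\to0$. Proposition~\ref{prop:eps}, applied to $U^\pm$, gives $p_\pm(x)\leq C\delta_x/x$. Summing over dyadic intervals and using \eqref{slope}, we get $\sigma(r)\leq C\delta_r$.

By this estimate and \eqref{mid}, Lemma~\ref{lm:flat} applies to a sequence of pairs \eqref{scale}, on small squares centred at the points of the positive real axis. On $(0,\infty)$ the limit objects satisfy
$$
c_\pm(x)=A_\pm x^{2s-2},\quad A_++A_->0,\qquad|h_j|\leq Cx^{2s},\qquad\kappa\leq Cx^{4s-2}.
$$
By \eqref{energy}, $(\kappa+\Pi)'=(2s-2)\Pi/x$. Hence $x^{2-2s}(\kappa+\Pi)$ is nonincreasing. It is also nonnegative and tends to zero as $x\to0$, so it vanishes. By \eqref{width} the width of the rescaled sheets is $o(\delta_r)$. Proposition~\ref{prop:sheets}, applied at the point $1$, yields $m=1$.
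\end{proof}

For the second case we need the following result of De Lellis, Focardi, and Ghinassi \cite[Theorem~2.2]{DFG}, which builds on \cite{AM}.

\begin{theorem}\label{thm:DFG}
There are $\e_1,\e_2>0$ with the following property. Let $K=\{\rho e^{i\vartheta(\rho)}:0<\rho<1\}$, with $\vartheta$ smooth and $\rho|\vartheta'|+\rho^2|\vartheta''|\leq\e_1$. Let $v\in H^1\cap C^{0,1/2}(B_1)$ be a scalar function which is harmonic off $K$ and vanishes on $K$. If \eqref{inner} holds with $q=(v_y+iv_x)^2$, then the curvature of $K$ is $O(\rho^{\e_2})$ as $\rho\to0$.
\end{theorem}

\begin{proposition}\label{prop:tip}
If $\Theta(0)>0$, then near $0$ the set $K$ is a single arc ending at $0$, of class $C^2$ up to $0$, and $|\nabla u(z)|^2\leq C/|z|$.
\end{proposition}

\begin{proof}
Every sequence $r\to0$ has a subsequence along which $K_r$ converges locally in the Hausdorff sense to a set $K_0$, and $v_r=r^{-1/2}v(r\,\cdot)$ converges locally uniformly to a function $V$. The set $K_0$ meets all circles centred at $0$. The function $V$ vanishes on $K_0$ and is harmonic off it. By \eqref{lap} the convergence is strong in $H^1_{loc}$, so the energy of $V$ in $B_\rho$ is $\Theta(0)\rho$. Thus equality holds for $V$ throughout \eqref{bon}, with $\alpha=2\pi$. After a rotation this forces
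\begin{equation}\label{tip}
V(\rho e^{it})=\xi\sqrt\rho\,\sin\tfrac t2\quad(0\leq t\leq2\pi),\qquad\tfrac\pi2|\xi|^2=\Theta(0),\qquad K_0=[0,\infty).
\end{equation}

Since $\nabla V$ is locally bounded in $\C\setminus\{0\}$, Proposition~\ref{prop:eps} bounds $\nabla u_r$ uniformly on compact subsets of $\C\setminus\{0\}$. The stress functions, normalized at the point $-1$, converge smoothly off $K_0$. By semiconvexity they converge locally uniformly in $\C\setminus\{0\}$. In the limit $\overline G{}'=|\xi|^2/(4z)$, so on the positive real axis $\im G^-$ is constant and $G^+-G^-=i\Theta(0)$. By Lemma~\ref{lm:graphs}, $\Theta(0)$ is an integer $m$, and $K_r$ consists of $m$ sheets in any fixed annulus. Proposition~\ref{prop:sheets} with $\delta_n=1$ gives $m=1$.

By Remark~\ref{rm:trace}, on annuli the single sheet converges smoothly to $K_0$, and $v_r$ converges smoothly up to it from both sides. As the sequence was arbitrary, we obtain the bound on $\nabla u$ and the representation
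\begin{equation}\label{polar}
K\setminus\{0\}=\{\rho e^{i\vartheta(\rho)}\}\quad\text{near }0,\qquad\rho|\vartheta'|+\rho^2|\vartheta''|\to0.
\end{equation}
If $d=1$ we conclude by Theorem~\ref{thm:DFG}.

If $d>1$, let $\psi$ map the upper half-plane conformally onto a small slit disc $B_r\setminus K$, with $\psi(0)=0$. By reflection $v\circ\psi=\im Z$ near $0$, where $Z$ is holomorphic and real on the real axis, and $(q\circ\psi)(\psi')^2=Z'\cdot Z'$. This function is nonnegative on the real axis. Near $0$ it is therefore equal to $(Z_0')^2$, for a scalar holomorphic $Z_0$ which is real on the axis. The scalar function $\im Z_0\circ\psi^{-1}$ vanishes on $K$ and gives rise to the same $q$. Its gradient is bounded by $|\nabla v|$, so it belongs to $H^1\cap C^{0,1/2}$ near $0$. Theorem~\ref{thm:DFG} applies to it after scaling.
\end{proof}

Propositions~\ref{prop:junc} and~\ref{prop:tip} show that $K$ is a regular network. Its smoothness away from tips and junctions follows from Remark~\ref{rm:trace}.

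\begin{proof}[Proof of Corollary~\ref{cor:min}]
Let $K=S_u$. The function $(u+tw)\circ\Psi_t^{-1}$ jumps only on $\Psi_t(K)$ and tends to $u$ in $L^1$. Hence $(u,K)$ is critical and locally stable, and $K$ is equivalent to a regular network. At a junction with four or more arcs, two consecutive arcs form an angle of at most $\pi/2$. In a disc of radius $r$ we replace them by the shortest network joining the centre to their two endpoints. This saves a length $cr+o(r)$, with $c>0$. Since $u$ is Lipschitz in each sector, it can be extended from the two neighbouring sectors at a cost $O(r^2)$. For $r$ small this contradicts local minimality. Finally, three unit vectors with zero sum form equal angles.
\end{proof}

\section{A stability result}\label{sec:stab}

In view of Lemma~\ref{lm:index}, the next proposition completes the proof of Theorem~\ref{thm:main}. Near points outside $K$ the pair minimizes the Dirichlet integral and is stable. At smooth points of $K$ the statement is contained, for $d=1$, in \cite[Proposition~6.3]{CMM}.

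\begin{proposition}
Let $(u,K)$ be a critical point such that $K$ is a regular network, and let $0\in K$. Then $(u,K)$ is stable in $B_r\setminus\{0\}$ for $r$ small.
\end{proposition}

\begin{proof}
By Lemma~\ref{lm:norm} the pair is normalized near each point of $K$. At a point with at least two arcs $\alpha(\rho)\leq\pi+o(1)$, so $\Theta=0$ by \eqref{bon}, and $\nabla u$ is bounded nearby. In particular $K$ is smooth in $B_r\setminus\{0\}$, by Remark~\ref{rm:trace}.

Let $(X,w)$ be a variation in $B_r\setminus\{0\}$, and let $\varphi$ be the normal component of $X$ on $K$. We use the formula of \cite[Theorem~3.6]{CMM} for the second derivative of the energy, when the function minimizes the Dirichlet integral in the deformed domain. We apply it to each component of $u$, counting the length only once. The curvature $H$ equals the jump of $|\nabla u|^2$, so the formula reduces, as in \cite[Remark~4.9]{CMM}, to the right-hand side of
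$$
2Q(X,w)\geq\int\big(|\partial_\tau\varphi|^2+H^2\varphi^2\big)\,d\mu-2\int|\nabla\dot u|^2.
$$
Here $\dot u$ is the derivative of the minimizing function, and it satisfies $\int|\nabla\dot u|^2=-\int[\partial_\tau(\varphi\,\partial_\tau u)\cdot\dot u]\,d\mu$. Let $Z$ be a function with compact support in $B_r\setminus\{0\}$, smooth up to $K$ from each side, with traces $Z^\pm=\varphi\,\partial_\tau u^\pm$. By Stokes' theorem the last integral equals $\pm\sum_\alpha\int\det(\nabla Z_\alpha,\nabla\dot u_\alpha)$. Hence $\|\nabla\dot u\|_2\leq\|\nabla Z\|_2$, and it suffices to find $Z$ such that
\begin{equation}\label{goal}
\int|\nabla Z|^2\leq\frac12\int|\partial_\tau\varphi|^2\,d\mu.
\end{equation}
We define $Z$ by linear interpolation in the angle on each arc of $\partial B_\rho\setminus K$.

If at least two arcs meet at $0$, then $|\nabla u|\leq C$, and $|\nabla^2u|\leq C/\rho$ by rescaled Schauder estimates. By Hardy's inequality,
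$$
\int|\nabla Z|^2\leq C\int\Big(\rho|\partial_\tau\varphi|^2+\frac{\varphi^2}\rho\Big)d\mu\leq Cr\int|\partial_\tau\varphi|^2\,d\mu,
$$
which gives \eqref{goal} for $r$ small.

Let now $0$ be a tip. Step~1 of the proof of Proposition~\ref{prop:junc} does not use stability and produces at least two half-lines, so $\Theta(0)>0$. In the proof of Proposition~\ref{prop:tip} stability serves only to show that $m=1$, which is now known. Thus \eqref{tip} and \eqref{polar} hold, with $|\xi|^2=2/\pi$ and with smooth convergence on annuli. Consequently the functions $b^\pm=\sqrt{2\pi\rho}\,\partial_\tau u^\pm$ satisfy $|b^\pm|\to1$, $b^++b^-\to0$, and $\rho\,\partial_\rho b^\pm\to0$. Setting $s=\log\rho$ and $\varphi=\sqrt\rho\,\psi(s)$, we compute, as $r\to0$,
$$
\int|\nabla Z|^2=(1+o(1))\int\Big(\frac{(\psi')^2}3+\frac{\psi^2}{\pi^2}\Big)ds,\qquad
\frac12\int|\partial_\tau\varphi|^2d\mu=(1+o(1))\int\Big(\frac{(\psi')^2}2+\frac{\psi^2}8\Big)ds.
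$$
Since $\pi^2>8$, \eqref{goal} follows.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lm:arc}]
Let $\gamma:[0,1]\to\Gamma$ be Lipschitz and onto. We lift $\sigma_1,\sigma_2$ to $[0,1]$ through the map $z\mapsto\min\gamma^{-1}(z)$, and denote by $\theta_1,\theta_2$ the distribution functions of the lifts. Let $j$ be the image under $\gamma$ of the vector measure $(\theta_1-\theta_2)\gamma'\,dt$. It is absolutely continuous with respect to $\mu$, and $\int\langle\nabla\varphi,dj\rangle=\int\varphi\,d(\sigma_2-\sigma_1)$ for every smooth $\varphi$. Hence $j-\nabla L$ is divergence free, and $i(j-\nabla L)=D\tilde w$ for some $\tilde w\in BV_{loc}(\R^2)$.

The singular part $ij$ is carried by $\Gamma$. Therefore $\tilde w\in SBV_{loc}$, $[\tilde w]\tau\mu=j$, and $|\nabla\tilde w|=|\nabla L|$. We subtract the mean of $\tilde w$ on $B_{3\ell}(p)\setminus B_{2\ell}(p)$ and cut off in this annulus. The bound on the gradient follows from Poincar\'e's inequality.
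\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:flat}]
We omit the index $n$. Let $U^+$, $U^-$, and $T$ be the parts of $S$ above $g_m$, below $g_1$, and between them. Unless otherwise stated, estimates refer to a fixed compact subset of $S'=(-l,l)\times(-l/4,l/4)$.

\step{Step 1. Harmonic approximation.}
By Poincar\'e's inequality on vertical segments, $\int_T|v|^2\leq C\delta^3$. By \eqref{lap} for $v1_T$, the energy in $T$ is locally $O(\delta^3)$.

On $(-l,l)\times(0,l/2)$ the function $v(x,y+g_m(x))$ vanishes for $y=0$ and solves an equation in divergence form with coefficients $I+O(\delta)$. Its gradient is thus within $C\delta^{3/2}$ in $L^2$ of the gradient of its harmonic replacement $\hat v_+$. We extend $\hat v_+$ by odd reflection; locally all its derivatives are $O(\delta^{1/2})$. Let $\hat u_+$ be such that $\hat u_++i\hat v_+$ is holomorphic, and define $\hat u_-,\hat v_-$ in the same way. Then, locally,
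\begin{equation}\label{approx}
\int_{U^\pm}|\nabla(u-\hat u_\pm)|^2=O(\delta^3),\qquad\hat c_\pm(x):=\delta^{-1}|\nabla\hat u_\pm(x,0)|^2\to c_\pm(x)\ \text{ smoothly}.
\end{equation}

\step{Step 2. The reduced energy.}
Let $a,b,\lambda\in C_c^\infty(-l,l)$ and $\psi\in C^\infty(-l,l)$. Near the real axis we set
$$
\Psi_t(x,y)=\Big(x+ta(x),\ \delta\psi(x+ta(x))+(1+t\lambda(x))(y-\delta\psi(x))+t\delta b(x)\Big),
$$
and we join this map to the identity inside $S'$ by a fixed cut-off in $y$. It sends the $j$-th sheet onto the graph of a function $\delta\gamma_{j,t}$. We also set $w_t=\sum_\pm1_{U^\pm}(\hat u_\pm\circ\Psi_t-\hat u_\pm)\in\T(S)^d$, and we denote by $\mathcal F(t)$ the energy of the pair $((u+w_t)\circ\Psi_t^{-1},\Psi_t(K))$. By criticality and stability,
\begin{equation}\label{Ft}
\mathcal F'(0)=0,\qquad\mathcal F''(0)=2Q(\dot\Psi_0,\dot w_0)+\delta F(\ddot\Psi_0,\ddot w_0)\geq0.
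\end{equation}
We claim that, up to a term independent of $t$,
\begin{equation}\label{red}
\mathcal F(t)=\delta^2\mathcal A(t)+O(\delta^3),\qquad\mathcal A(t):=\int\Big(\frac12\sum_j(\gamma_{j,t}')^2-\hat c_+\gamma_{m,t}+\hat c_-\gamma_{1,t}\Big)dx.
\end{equation}
The integral is taken over a compact interval containing the supports of $a,b,\lambda$, and the error is estimated in $C^2$ with respect to $t$. Derivatives in $t$ are always computed after pulling the integrals back by $\Psi_t$, so that they fall only on smooth functions.

The length is $\frac12\delta^2\sum_j\int(\gamma'_{j,t})^2+O(\delta^4)$, up to a constant. The region $\Psi_t(T)$ contributes $O(\delta^3)$. In $\Psi_t(U^+)$ the deformed function is $\hat u_++(u-\hat u_+)\circ\Psi_t^{-1}$, and its energy consists of three terms.

The energy of the second summand is $O(\delta^3)$ by \eqref{approx}. That of the first one is $-\delta^2\int\hat c_+\gamma_{m,t}+O(\delta^3)$ up to a constant, because $\int_0^y|\nabla\hat u_+|^2=\delta\hat c_+y+O(\delta y^2)$. The mixed term is the integral of a Jacobian. Its increment between $0$ and $t$ equals
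$$
\pm2\sum_\alpha\int_{U^+}\det\big(\nabla Z_{t,\alpha},\nabla(u-\hat u_+)_\alpha\big),\qquad Z_t:=\hat v_+\circ\Psi_t-\hat v_+,
$$
and depends on the compactly supported function $Z_t$ only through its trace on the graph of $g_m$. Since $\hat v_+$ vanishes on the axis, this trace and its $t$-derivatives are $O(\delta^{3/2})$ in $W^{1,\infty}$. We replace $Z_t$ by its trace multiplied by a cut-off in $y$, and obtain $O(\delta^3)$ from \eqref{approx}. The region $U^-$ is treated in the same way, and \eqref{red} is proved.

\step{Step 3. Passage to the limit.}
By \eqref{Ft} and \eqref{red}, $\mathcal A'(0)\to0$ and $\liminf\mathcal A''(0)\geq0$. Choosing $a=\lambda=\psi=0$ we find $m\bar\gamma''=c_--c_+$, so $\bar\gamma$ is smooth.

We may therefore take $\psi=\bar\gamma$ and $b=0$. Put $k_j=g_j/\delta-\bar\gamma$ and $k_{j,t}=\gamma_{j,t}-\bar\gamma$, so that $k_{j,t}(x+ta)=(1+t\lambda)k_j(x)$. The term $\int\bar\gamma'\sum_jk_{j,t}'$ equals $-\int\bar\gamma''\sum_jk_{j,t}$ up to a constant. The latter tends to zero with its $t$-derivatives, because $\sum_jk_j\to0$ uniformly. Apart from this term and a constant, $\mathcal A(t)$ equals
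$$
\int\bigg(\sum_j\frac{\big((1+t\lambda)k_j'+t\lambda'k_j\big)^2}{2(1+ta')}-(1+t\lambda)(1+ta')\big(\hat c_+(x+ta)\,k_m-\hat c_-(x+ta)\,k_1\big)\bigg)dx.
$$
For $\lambda=0$ the derivative at $t=0$ tends to
$$
-\int\big(a'(\kappa+\Pi)+a(c_+'h_m-c_-'h_1)\big),
$$
which gives \eqref{energy}. For $\lambda=a'$ and $c_\pm$ constant, the coefficient of $t^2$ tends to
$$
\int\Big(\frac12(a'')^2\sum_jh_j^2-(a')^2\,\Pi\Big),
$$
which gives \eqref{dil}.
\end{proof}

\end{document}
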